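\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{\textbf{Affine algebraic structures on stabilized Weinstein manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every simply connected Weinstein manifold $W$ of finite type and dimension at most $8$, the product $W\times\C$ is Stein deformation equivalent to a smooth affine variety. The main ingredient is a converse to the Andreotti--Frankel theorem: every simply connected finite complex of dimension $d\leq4$ is homotopy equivalent to a smooth affine $d$-fold. In arbitrary dimension, we prove that $T^\ast Y\times\C$ is Stein deformation equivalent to a smooth affine variety for every projective manifold $Y$.
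\end{abstract}

\section{Introduction}\label{section:intro}

Varieties are defined over $\C$, and Stein and Weinstein manifolds are connected and of finite type. By \cite{ce}, a Weinstein manifold determines a Stein structure up to deformation, and we pass freely between the two notions. We say that a Stein manifold is \textit{of affine type} if it is Stein deformation equivalent to a smooth affine variety. Answering a question of Ivan Smith, Li \cite{li} showed that $T^\ast\Sigma_g\times\C$ is of affine type for the closed oriented surfaces $\Sigma_g$ of genus $g\geq2$. He also observed that for a general Stein surface $W$, the fundamental group can prevent $W\times\C$ from being of affine type. Our main result is that in low dimensions no obstruction remains once the fundamental group is trivial.

\begin{theorem}\label{theorem:main}
If $W$ is a simply connected Weinstein manifold of real dimension at most $8$, then $W\times\C$ is of affine type. More generally, let $X$ be a simply connected subcritical Stein manifold of complex dimension at least $3$ which is homotopy equivalent to a complex of dimension at most $4$. Then $X$ is of affine type.
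\end{theorem}

A smooth affine $d$-fold has the homotopy type of a finite complex of dimension at most $d$ \cite{af}. Theorem \ref{theorem:main} rests on the following converse, in which there is no restriction on torsion, cup products or Chern classes.

\begin{theorem}\label{theorem:AF}
Let $2\leq d\leq4$, let $K$ be a simply connected finite complex of dimension at most $d$, and let $\kappa\in\mathit{KU}^0(K)$ have rank $d+1$. There exist a smooth affine $d$-fold $U$, an algebraic line bundle $L$ on $U$, and a homotopy equivalence $U\to K$ under which $\kappa$ pulls back to $[TU]+[L]$.
\end{theorem}

Our second result has no bound on the dimension and allows non-trivial fundamental groups.

\begin{theorem}\label{theorem:proj}
Let $Y$ be a smooth projective variety of positive dimension, $X$ a subcritical Stein manifold, and $f:Y\to X$ a homotopy equivalence. If $f^\ast[TX]$ lies in the image of $K_0(Y)\to\mathit{KU}^0(Y)$, then $X$ is of affine type.
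\end{theorem}

\begin{corollary}\label{corollary:cotangent}
$T^\ast Q\times\C$ is of affine type if $Q$ is a simply connected closed $4$-manifold, or a projective manifold of any dimension.
\end{corollary}

The existence statement of \cite{li} is the case where $Q$ is a projective curve. That argument matches first Chern classes, which suffices over a curve. It starts from an algebraic variety with the homotopy type of $Q$, and for Theorem \ref{theorem:main} producing such a variety is the main difficulty. The closest earlier constructions we know of treat particular families: the affine bundles of Jouanolou \cite{jou}, the good complexifications of Totaro \cite{tot}, and the smooth models of spheres and suspensions in \cite{adf,ado}. Casals and Murphy \cite{cm} identified the Weinstein structures of several explicit affine hypersurfaces by means of flexibility.

None of the hypotheses in Theorem \ref{theorem:main} can simply be dropped. The factor $\C$ is needed, since McLean \cite{mcl} proved that $T^\ast Q$ is not symplectomorphic to an affine variety when $Q$ is a simply connected $4$-manifold with $b_2(Q)\geq3$. Simple connectivity is needed by Li's example. Some bound on the dimension is needed, since Morgan \cite{mor} found simply connected finite complexes that are not homotopy equivalent to smooth varieties, and every finite complex has a subcritical Stein thickening. We do not determine the optimal bound. In particular, the case $\dim W=10$ remains open.

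Here is an outline of the proof of Theorem \ref{theorem:AF} for $d=4$. In Section \ref{section:construction} we take an affine threefold $V\to\A^1$ realizing $H_2(K)$, and replace one fiber of $V\times\A^1$ by a line bundle over a Danielewski surface $C$. Each $2$-sphere of $C$ then contributes a $4$-cell. The gluing is prescribed by Laurent series, and is made algebraic by a smoothening process. In Section \ref{section:homotopy} we read off the attaching maps from the orders of contact of these series, which we are free to choose. Section \ref{section:tangent} corrects the tangent bundle. The $h$-principle gives Theorem \ref{theorem:main} in Section \ref{section:h}. Theorem \ref{theorem:proj} needs a different and shorter construction, given in Section \ref{section:proj}.

\section*{Acknowledgements}
The strategy of applying the subcritical $h$-principle to a line bundle over an affine variety is taken from \cite{li}. Lemma \ref{lemma:mod} is a form of results of Kaliman and Zaidenberg \cite{kz}. Lemma \ref{lemma:neron} adapts N\'eron's smoothening \cite{blr}, Proposition \ref{proposition:h} uses Mazur's stable equivalence argument \cite{maz}, and Lemma \ref{lemma:prouhet} uses the product familiar from the Prouhet--Tarry--Escott problem.

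\section{Construction of the affine fourfolds}\label{section:construction}

Homology has integer coefficients, and the relative homology of a map is that of its mapping cylinder.

\begin{lemma}\label{lemma:mod}
Let $\pi:M'\to M$ be a morphism of smooth connected varieties. Let $G\subset M$ be a smooth divisor whose scheme-theoretic preimage $G'$ is a smooth divisor. Suppose that $M'\setminus G'\to M\setminus G$ is an isomorphism and that $\pi(G')$ meets every component of $G$. Then $\pi$ is an isomorphism on fundamental groups, and $H_k(M,M')\cong H_{k-2}(G,G')$.
\end{lemma}
\begin{proof}
Meridians of $G'$ map to meridians of $G$, and both fundamental groups are obtained from $\pi_1(M\setminus G)$ by killing meridians. For the homology, apply the Thom isomorphisms to the exact sequence of the triple $(M,M',M\setminus G)$.
\end{proof}

Suppose that $M$ is affine, $G=\{f=0\}$, and $Z\subset G$ is a smooth divisor meeting every component. The \textit{modification along $G$ with center $Z$} is $M'=\Spec\cO(M)[I_Z/f]$. It satisfies the hypotheses of the lemma, with $G'$ an $\A^1$-bundle over $Z$. When $M$ is an affine space, $M'$ is simply connected and
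\begin{equation}\label{eq:mod}
\widetilde H_k(M')\cong H_{k-1}(G,Z).
\end{equation}

\subsection*{The base threefold}

Fix $K$ as in Theorem \ref{theorem:AF} with $d=4$, and write $H_2(K)=\Z^b\oplus\bigoplus_{j=1}^\tau\Z/k_j$. Let $e$ be a large integer. In $\A^3$ with coordinates $(x,s,z)$, consider
\begin{align}
G_0&=\{x=0\},&Z_0&=\Big\{x=0,\ \prod_{i=0}^b(z^e-s-i)=0\Big\},\label{eq:centers}\\
G_j&=\{xs=j\},&Z_j&=\{xs=j,\ z^{k_j}=s\}\qquad(1\leq j\leq\tau).\nonumber
\end{align}
The $G_j$ are pairwise disjoint. Let $V$ be the modification along their union with center $\bigcup Z_j$. Thus $V$ is the hypersurface $x\prod_{j\geq1}(xs-j)\,y=R(x,s,z)$, where $R$ restricts on each $G_j$ to the displayed equation of $Z_j$.

The function $s:V\to\C$ is a topological fiber bundle outside a finite set \cite{ver}, which we enlarge to contain $0,-1,\dots,-b$. Choose a closed ray $\Gamma$ starting at a point $s_0$, and an open half-strip $\Delta\supset\Gamma$ avoiding this finite set. Put
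\[
t=s-s_0,\qquad\xi=xs,\qquad F(\xi)=\prod_{j=0}^\tau(\xi-j).
\]
Over $\Delta$ the equation of $V$ is $F(\xi)y=sR$. On $\{\xi=j\}$ we have $R=\prod_{i\geq0}(z-\rho_{ji}(t))$, a finite product in which the $\rho_{ji}$ are algebraic functions, holomorphic and everywhere distinct on $\Delta$. We obtain disjoint divisors
\[
D_{ji}=\{\xi=j,\ z=\rho_{ji}\}
\]
over $\Delta$. Let $\Lambda$ be the set of pairs $\lambda=(j,i)$ with $i\neq0$, and put $r=|\Lambda|\geq e-1$. Let $S$ be the fiber of $V$ over $s_0$, which we identify topologically with all fibers over $\Delta$.

\begin{lemma}\label{lemma:V}
$V$ is a simply connected Moore space with $H_2(V)\cong H_2(K)$, and $H^2(V)$ is spanned by divisors. The surface $S$ is homotopy equivalent to a wedge of $r$ two-spheres, and the classes $d_\lambda=[D_\lambda]$, $\lambda\in\Lambda$, form a basis of $H^2(S)$. The map $H_2(S)\to H_2(V)$ is surjective.
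\end{lemma}
\begin{proof}
The curve $Z_0$ consists of $b+1$ disjoint affine lines, and $Z_j\to G_j$ is homotopically the degree $k_j$ map of a circle. So $H_1(G_0,Z_0)=\Z^b$ and $H_1(G_j,Z_j)=\Z/k_j$, and the other relative groups vanish. Now apply (\ref{eq:mod}). The group $H^2(V)$ is dual to $\widetilde H_0(Z_0)$, so it is spanned by the components of the exceptional divisor over $Z_0$.

The surface $S$ is a modification of $\A^2$ along parallel lines with finite centers, so (\ref{eq:mod}) also describes $S$, compatibly with the inclusion into $V$. Each $H_1(G_j,Z_j)$ is generated by paths in the line $G_j\cap\{s=s_0\}$ with endpoints on $Z_j$. This gives the surjectivity.
\end{proof}

\begin{lemma}\label{lemma:K1}
For large $e$, the complex $K$ is a homotopy pushout $V\cup_SK_1$, where
\begin{equation}\label{eq:K1}
K_1=\Big(S\vee\bigvee_{\lambda\in\Lambda}S^3\Big)\cup e_1^4\cup\dots\cup e_\sigma^4.
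\end{equation}
A space of this form is determined, up to homotopy equivalence relative to $S$, by the cellular boundaries $h_\nu=\partial e^4_\nu\in\Z^\Lambda$ and the products $d_\lambda d_\mu\in H^4(K_1)$.
\end{lemma}
\begin{proof}
The $3$-skeleton of $K$ is equivalent to the wedge of $V$ with some $3$-spheres. By taking $e$ large and adding cancelling pairs of cells, we may assume that there are exactly $r$ of them. Whitehead's exact sequence \cite{whi} identifies the map $\pi_3(S)\to\pi_3(V)$ with the map induced by $H_2(S)\to H_2(V)$ on his universal quadratic functor. It is therefore surjective. So the attaching maps of the $4$-cells lift to $S\vee\bigvee S^3$, which proves the first claim.

Hopf invariants identify $\pi_3(S)$ with the symmetric integer $\Lambda\times\Lambda$ matrices. The attaching class of $e^4_\nu$ is a pair $(q_\nu,h_\nu)\in\pi_3(S)\oplus\Z^\Lambda$, and $d_\lambda d_\mu$ is represented by the cochain $e_\nu^4\mapsto q_\nu(\lambda,\mu)$. If the pairs $(q'_\nu,h_\nu)$ give the same products, then $q'_\nu-q_\nu=\chi(h_\nu)$ for some homomorphism $\chi:\Z^\Lambda\to\pi_3(S)$. The self-equivalence of $S\vee\bigvee S^3$ that fixes $S$ and adds $\chi$ to the $3$-spheres carries one set of attaching maps to the other.
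\end{proof}

We fix $K_1$ and the data $(q_\nu,h_\nu)$ for $1\leq\nu\leq\sigma$, and we put $q_0=0$, $h_0=0$.

\subsection*{Attaching a divisor}

\begin{lemma}\label{lemma:neron}
Let $C=\Spec B$ be a smooth connected affine variety. Let $A$ be a regular domain of finite type over $\C[t^{\pm1}]$ with $\dim A=\dim C+2$. Let $\phi:A\to B((t))$ be a $\C[t^{\pm1}]$-algebra homomorphism with $t$-adically dense image. Then there is a smooth affine variety $U$ with $\C[t]\subset\cO(U)$ and $\cO(U)[1/t]=A$ such that:
\begin{enumerate}
\item $\phi$ induces a surjection from the $t$-adic completion of $\cO(U)$ onto $B[[t]]$;
\item the scheme $E=\{t=0\}$ is the total space of a line bundle over $C$, whose zero section is given by $\phi$.
\end{enumerate}
The modification of $U$ along $E$ with center $C$ has the same properties.
\end{lemma}
\begin{proof}
By density there is a finitely generated $\C[t]$-subalgebra $A'\subset\phi^{-1}(B[[t]])$ with $A'[1/t]=A$ that surjects onto $B$. Its completion $\cR$ surjects onto $B[[t]]$. Let $J$ be the kernel. By excellence $\cR[1/t]$ is regular, and $J[1/t]$ is a prime of height one. Hence $N=(J/J^2)[1/t]$ is an invertible $B((t))$-module. Since $B[[t]]$ is regular, there is an invertible $B[[t]]$-submodule $N_0\subset N$ with $N_0[1/t]=N$. We may scale $N_0$ so that it contains the image of $J$.

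Lift generators of $N_0$ to $f_1,\dots,f_k\in J[1/t]$, and define subrings of $\cR[1/t]$ by
\[
\cR_0=\cR[f_1,\dots,f_k],\qquad\cR_{i+1}=\cR_i[J_i/t],\qquad J_i=\ker(\cR_i\to B[[t]]).
\]
The ideal $J_0$ is generated by $J$ and $f_1,\dots,f_k$, so $J_0/J_0^2$ modulo $t$-power torsion is $N_0$. The ideal $J_{i+1}$ is generated by $J_i/t$. Thus division by $t$ gives a surjection $J_i/J_i^2\to J_{i+1}/J_{i+1}^2$, which is bijective after inverting $t$. If $f\in J_i$ and $t^cf\in J_i^2$ with $c\geq1$, then $t^{c-1}(f/t)\in J_{i+1}^2$. The exponent of the torsion therefore drops at each step, and $J_i/J_i^2$ is invertible for all large $i$.

The ring $\cR$ is flat over $A'$, and $\cR[1/t]=\cR+A$. So $\cR_i=\cR\otimes_{A'}A_i$ for a finitely generated algebra $A'\subset A_i\subset A$, and $\cR_i$ and $A_i$ have the same completion. For large $i$, Nakayama's lemma shows that $J_i$ is locally principal along $C$. Its quotient $B[[t]]$ is regular, and $t$ cuts out $C$ in it. Hence $\Spec A_i$ and its fiber over $t=0$ are smooth along $C$, and $C$ is a divisor in this fiber. Now $A_{i+1}=A_i[I_C/t]$, so its fiber over $t=0$ is an $\A^1$-bundle over $C$, with a section induced by $\phi$. We can take $U=\Spec A_{i+1}$ for any large $i$.
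\end{proof}

We apply the lemma to $A=\cO(V)[t^{-1},\omega]$, where $\omega$ is a new variable, and to the Danielewski surface
\[
C=\Big\{uw=\prod_{\nu=0}^\sigma(v-\nu)\Big\}\subset\A^3.
\]
The divisor $\{u=0\}$ consists of the lines $\ell_\nu=\{u=0,\ v=\nu\}$. By (\ref{eq:mod}), $C$ is a wedge of $\sigma$ two-spheres. The classes $[\ell_1],\dots,[\ell_\sigma]$ form a basis of $H^2(C)$, and $\sum_{\nu=0}^\sigma[\ell_\nu]=0$.

We now encode $(q_\nu,h_\nu)$ in Laurent series. Choose $n$ so that all the numbers $n_{\nu\lambda}=h_\nu(\lambda)+n$ are at least $r$. Choose disjoint index sets $I_{\nu\lambda}$ of cardinality $n_{\nu\lambda}$, for $0\leq\nu\leq\sigma$ and $\lambda\in\Lambda$. For a large integer $n'$, there are distinct non-zero $\alpha_a\in t\C[t]$, indexed by the union of these sets, with
\begin{equation}\label{eq:offdiag}
\sum_{a\in I_{\nu\lambda},\ a'\in I_{\nu\mu}}\ord_t(\alpha_a-\alpha_{a'})=q_\nu(\lambda,\mu)+n'\qquad(\lambda\neq\mu).
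\end{equation}
Indeed, if all the linear terms are different, the sum equals $n_{\nu\lambda}n_{\nu\mu}$. We can raise it by any amount by giving one pair $(a,a')$ a higher order of contact. Since $n_{\nu\lambda}\geq r$, disjoint pairs can be used for the different $\{\lambda,\mu\}$. Finally, choose integers $\theta_a$ with
\begin{equation}\label{eq:diag}
\sum_{a\in I_{\nu\lambda}}\Big(\sum_{a'\in I_{\nu\lambda}\setminus\{a\}}\ord_t(\alpha_a-\alpha_{a'})-\theta_a\Big)=q_\nu(\lambda,\lambda).
\end{equation}
For $a\in I_{\nu\lambda}$ we write $\lambda(a)=\lambda$, and $j(a)$ for the first entry of $\lambda$.

Let $\widehat C=\Spec B[[t]]$. The ring $B[[t]]/(u-\alpha_a)$ is $t$-adically complete with reduction $B/(u)$. Idempotents lift, so $\{u=\alpha_a\}\subset\widehat C$ has one connected component through each $\ell_\nu$. For $a\in I_{\nu\lambda}$, let $\widehat\ell_a$ be the component through $\ell_\nu$.

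\begin{lemma}\label{lemma:phi}
There is a homomorphism $\phi:A\to B((t))$ as in Lemma \ref{lemma:neron} with the following properties.
\begin{enumerate}
\item For $\lambda\in\Lambda$, the closure in $\widehat C$ of the pullback of $D_\lambda$ is $\sum_{\lambda(a)=\lambda}\widehat\ell_a$.
\item For every $a$, we have $\phi(\xi)-j(a)\equiv t^{\theta_a}(u-\alpha_a)$ modulo $(u-\alpha_a)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By interpolation, choose $p\in\C((t))[u]$ with
\[
p(\alpha_a)=j(a),\qquad p'(\alpha_a)=t^{\theta_a},\qquad F(p(0))\neq0.
\]
Put $\Theta=\prod_a(u-\alpha_a)$. It is coprime to $p'$, so there are $\beta,\gamma\in\C((t))[u]$ with $\gamma\Theta^2-\beta p'=1$. For a large integer $M$, set
\[
\widehat\xi=p(u)+t^M\gamma\Theta^2v,\qquad\widehat\omega=u+t^M\beta v.
\]
Then $\widehat\xi$ satisfies (2). Let $\mathcal P=\C[u,v][[t]]\subset B[[t]]$. Taylor expansion shows that, for large $M$,
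\begin{equation}\label{eq:uv}
\widehat\omega\equiv u,\qquad t^{-M}\big(\widehat\xi-p(\widehat\omega)\big)\equiv v\pmod{t\mathcal P}.
\end{equation}
Also $F(\widehat\xi)$ is a unit modulo $u$ for large $M$. So $fu+gF(\widehat\xi)=1$ for some $f,g\in\mathcal P[1/t]$.

The scheme $\Spec B((t))/(F(\widehat\xi))$ is the disjoint union of the schemes $\{\widehat\xi=j\}$. By (2), each $\widehat\ell_a\setminus\{t=0\}$ is open and closed in it. Choose $z_0\in B((t))$ equal to $\rho_{\lambda(a)}$ on each $\widehat\ell_a\setminus\{t=0\}$, and equal to $\rho_{j0}$ on the rest of $\{\widehat\xi=j\}$. For a large integer $M'$, set
\[
\widehat z=z_0+t^{-M'}F(\widehat\xi)\,w.
\]
Then $F(\widehat\xi)$ divides $R(\widehat\xi/s,s,\widehat z)$. We can therefore define $\phi$ by
\[
x\mapsto\widehat\xi/s,\qquad z\mapsto\widehat z,\qquad y\mapsto sR(\widehat\xi/s,s,\widehat z)/F(\widehat\xi),\qquad\omega\mapsto\widehat\omega.
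\]
Property (1) follows from the choice of $z_0$.

It remains to prove density. The closure $\overline A$ of the image is a ring containing $\C((t))$. By (\ref{eq:uv}) it contains $\mathcal P$. Since $w=fuw+gF(\widehat\xi)w$, we have
\[
w+t^{M'}gz_0=f\prod_{\nu=0}^\sigma(v-\nu)+t^{M'}g\widehat z\in\overline A.
\]
Neither $g$ nor $z_0$ depends on $M'$, so for large $M'$ the left side is congruent to $w$ modulo $tB[[t]]$. Thus $\overline A$ contains lifts of generators of $B$, and $\overline A=B((t))$.
\end{proof}

Let $U$ be the affine fourfold given by Lemma \ref{lemma:neron}. Then $U\setminus E=(V\setminus S)\times\A^1$, and $\widehat C$ is a smooth formal hypersurface in $U$, transverse to $E$. Let $U_\Delta$ be the part of $U$ over $\Delta$, and let $\overline D_{ji}\subset U_\Delta$ be the closure of $(D_{ji}\setminus S)\times\A^1$. These divisors are algebraic over an \'etale neighborhood of $s_0$, so they can be restricted to $\widehat C$.

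After further modifications with center $C$, we may assume:
\begin{quote}
$(\ast)$\quad The restriction of $\overline D_{ji}$ to $\widehat C$ is the closure of the pullback of $D_{ji}$ by $\phi$, and $\overline D_{ji}\cap E$ is pulled back from $C$.
\end{quote}
To see this, let $g$ be a local equation of $\overline D_{ji}$ and write $g|_{\widehat C}=t^cg_0$ with $t\nmid g_0$. The integer $c$ does not depend on the point of $C$. Each modification divides the ideal of $\widehat C$ by $t$. After $c+1$ or more of them, $g/t^c$ is regular and restricts on $E$ to the pullback of $g_0|_C$. It is then a local equation for the new closure.

\section{The homotopy type}\label{section:homotopy}

Let $\widetilde\ell_\nu\subset E$ be the preimage of $\ell_\nu$. It has codimension $2$ in $U$. By $(\ast)$ and Lemma \ref{lemma:phi},
\begin{equation}\label{eq:restr}
\overline D_\lambda\cap E=\sum_{\nu=0}^\sigma n_{\nu\lambda}\widetilde\ell_\nu\qquad(\lambda\in\Lambda).
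\end{equation}

\begin{lemma}\label{lemma:cup}
For $\lambda,\mu\in\Lambda$ we have $[\overline D_\lambda][\overline D_\mu]=\sum_{\nu=1}^\sigma q_\nu(\lambda,\mu)[\widetilde\ell_\nu]$ in $H^4(U_\Delta)$.
\end{lemma}
\begin{proof}
There are two kinds of relations in $H^4(U_\Delta)$. Since $\sum[\ell_\nu]=0$ in $H^2(C)$, and since the divisor $E$ in (\ref{eq:restr}) is principal,
\begin{equation}\label{eq:rel}
\sum_{\nu=0}^\sigma[\widetilde\ell_\nu]=0,\qquad\sum_{\nu=0}^\sigma n_{\nu\lambda}[\widetilde\ell_\nu]=0.
\end{equation}
The $D_{ji}$ are disjoint, so $\overline D_\lambda$ meets any other $\overline D_{ji}$ only along the $\widetilde\ell_\nu$. The intersection is therefore proper. As $\widehat C$ meets $\widetilde\ell_\nu$ transversely in $\ell_\nu$, the multiplicity can be computed in the local ring of $\widehat C$ at the generic point of $\ell_\nu$. This ring is regular with parameters $u,t$, and in it $\overline D_\lambda$ has the equation $\prod_{a\in I_{\nu\lambda}}(u-\alpha_a)$.

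For $\lambda\neq\mu$ the multiplicity is thus the sum in (\ref{eq:offdiag}). The constant $n'$ drops out by (\ref{eq:rel}).

Now let $\mu=\lambda=(j,i)$. There is an integer $m$ such that $\sum_{i'}\overline D_{ji'}$ is the divisor of $t^{-m}(\xi-j)$. Hence $[\overline D_\lambda]^2=-[\overline D_\lambda][D']$, where $D'=\sum_{i'\neq i}\overline D_{ji'}$. In our local ring, $D'$ has the equation
\[
t^{-m}(\phi(\xi)-j)\Big/\prod_{a'\in I_{\nu\lambda}}(u-\alpha_{a'}).
\]
For $a\in I_{\nu\lambda}$, Lemma \ref{lemma:phi}(2) shows that its order on the branch $u=\alpha_a$ is
\[
\theta_a-m-\sum_{a'\in I_{\nu\lambda}\setminus\{a\}}\ord_t(\alpha_a-\alpha_{a'}).
\]
Summing over $a$ and using (\ref{eq:diag}), we get $[\overline D_\lambda]^2=\sum_\nu\big(q_\nu(\lambda,\lambda)+mn_{\nu\lambda}\big)[\widetilde\ell_\nu]$. The terms with $m$ drop out by (\ref{eq:rel}).
\end{proof}

\begin{proposition}\label{proposition:type}
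$U$ is homotopy equivalent to $K$, and $\mathrm{Pic}(U)\to H^2(U)$ is surjective.
\end{proposition}
\begin{proof}
We have $U_\Delta\setminus E\simeq S\times S^1$, and $E\simeq C$ has trivial normal bundle. So $U_\Delta$ is a homotopy pushout
\[
(S\times S^1)\cup_{C\times S^1}(C\times D^2),
\]
where the gluing map respects the projections to $S^1$. The base point of $C$ contributes a $2$-cell killing the circle. Since $S$ is a wedge of $2$-spheres, the result is equivalent to $S\vee\bigvee_\Lambda S^3$, with the $3$-spheres corresponding to $H_2(S)\otimes[S^1]$. The $2$-spheres of $C$, dual to $[\ell_1],\dots,[\ell_\sigma]$, contribute $4$-cells $e^4_1,\dots,e^4_\sigma$. By the Thom isomorphism, the cochain dual to $e^4_\nu$ represents $[\widetilde\ell_\nu]$.

Thus $U_\Delta$ has the form (\ref{eq:K1}), and $[\overline D_\lambda]$ restricts to $d_\lambda$ on $S$. The boundaries of the $4$-cells are given by the map $H_2(C)\to H_2(S)$. By (\ref{eq:restr}), this map is dual to
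\[
d_\lambda\mapsto\sum_{\nu=0}^\sigma n_{\nu\lambda}[\ell_\nu]=\sum_{\nu=1}^\sigma h_\nu(\lambda)[\ell_\nu].
\]
Hence $\partial e^4_\nu=h_\nu$. By Lemmas \ref{lemma:K1} and \ref{lemma:cup}, $U_\Delta\simeq K_1$ relative to $S$.

Let $V'$ be the part of $V$ over $\C\setminus\Gamma$. Both $\Delta$ and $\Delta\setminus\Gamma$ are contractible, so $V'\hookrightarrow V$ is a homotopy equivalence. The open sets $V'\times\A^1$ and $U_\Delta$ cover $U$, and their intersection is equivalent to $S$. Therefore $U\simeq V\cup_SK_1\simeq K$.

Finally, $H^2(U)$ and $H^2(V)$ inject into $H^2(S)$ with the same image. The divisors on $V$ from Lemma \ref{lemma:V} give divisors on $U\setminus E$, whose closures then span $H^2(U)$.
\end{proof}

\section{The tangent bundle}\label{section:tangent}

\begin{lemma}\label{lemma:c2}
For every $\eta\in H^4(U)$ there are a smooth affine fourfold $U'$ and a morphism $\pi:U'\to U$ which is a homotopy equivalence, such that
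\[
c_1(U')=\pi^\ast c_1(U),\qquad c_2(U')=\pi^\ast(c_2(U)+\eta).
\]
\end{lemma}
\begin{proof}
Let $\iota:E\to U$ be the inclusion. The Gysin map $\iota_\ast:H^2(E)\to H^4(U)$ is surjective, because $U\setminus E$ is equivalent to an affine threefold. Write $E$ as the total space of a line bundle $N$ on $C$. Since $\sum[\ell_\nu]=0$, there is a divisor $Z=\sum_{\nu=0}^\sigma m_\nu\ell_\nu$ with all $m_\nu\geq1$ and $\iota_\ast(c_1(N)+[Z])=\eta$.

Let $g$ be the canonical section of $\cO_C(Z)$. As $C$ is affine, $N(Z)$ has a section $f$ whose restriction to each line $\ell_\nu$ has exactly one zero, which is simple. Let $C'\subset E$ be the set of vectors $\mathbf n$ with $g\mathbf n=f$. This is a smooth surface of class $c_1(N)+[Z]$. Its projection to $C$ is an isomorphism away from $\{u=0\}$, and the preimage of each $\ell_\nu$ is one reduced affine line. By Lemma \ref{lemma:mod}, $C'\to C$ is a homotopy equivalence, and hence so is $C'\to E$.

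Let $U'$ be the modification of $U$ along $E$ with center $C'$, and let $\iota':E'\to U'$ be its exceptional divisor. By Lemma \ref{lemma:mod} again, $\pi:U'\to U$ is a homotopy equivalence. In local coordinates $\pi$ is $(t,x_1,x_2,x_3)\mapsto(t,tx_1,x_2,x_3)$, which gives an exact sequence
\[
0\to TU'\to\pi^\ast TU\to\iota'_\ast\mathcal Q\to0,
\]
where $\mathcal Q$ is the pullback of the normal bundle of $C'$ in $E$. Since $E'$ is principal, Riemann--Roch without denominators (\cite{ful}, Theorem 15.3) gives $c_1(\iota'_\ast\mathcal Q)=0$ and $c_2(\iota'_\ast\mathcal Q)=-\iota'_\ast c_1(\mathcal Q)$. As $\pi$ is transverse to $E$, we have $\iota'_\ast c_1(\mathcal Q)=\pi^\ast\iota_\ast[C']=\pi^\ast\eta$. The Whitney formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:AF}]
On a complex of dimension at most $4$, a class in $\mathit{KU}^0$ is determined by its rank, $c_1$ and $c_2$. For $d=4$, Proposition \ref{proposition:type} provides $U\simeq K$ and an algebraic line bundle $L$ with $c_1(U)+c_1(L)=c_1(\kappa)$. Apply Lemma \ref{lemma:c2} with $\eta=c_2(\kappa)-c_2(TU\oplus L)$. The pair $(U',\pi^\ast L)$ is as required.

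For $d\leq3$, the complex $K$ is a wedge of a Moore space and $3$-spheres, so it is determined by its homology. It suffices to realize this homology by a simply connected affine $d$-fold whose $H^2$ is spanned by divisors. For $d=2$, take $\{xy=\prod_{i=0}^b(z-i)\}$. For $d=3$, add to (\ref{eq:centers}) one further component $G_j=\{xs=j\}$ for each $3$-sphere, with center $Z_j=\{xs=j,\ z(s-1)=1\}$. The only non-zero homology group of such a pair is $H_2(G_j,Z_j)=\Z$. So by (\ref{eq:mod}) each new component adds $\Z$ to $H_3$ and changes nothing else.
\end{proof}

\section{Applying the $h$-principle}\label{section:h}

We use the following theorem of Cieliebak and Eliashberg. Subcritical Stein structures are flexible, so it applies to them.

\begin{theorem}[\cite{ce}, Theorem 15.14]\label{theorem:CE}
On a manifold of real dimension $2n>4$, two flexible Stein structures are Stein homotopic whenever their complex structures are homotopic through almost complex structures.
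\end{theorem}

\begin{proposition}\label{proposition:h}
Let $X_0$ and $X_1$ be subcritical Stein manifolds of complex dimension $n\geq3$. If there is a homotopy equivalence $f:X_0\to X_1$ with $f^\ast[TX_1]=[TX_0]$ in $\mathit{KU}^0(X_0)$, then $X_0$ and $X_1$ are Stein deformation equivalent.
\end{proposition}
\begin{proof}
Since $X_0$ has homotopy dimension less than $n$, there is an isomorphism of complex bundles $\Phi:TX_0\to f^\ast TX_1$. The manifold $X_0$ is open, so by immersion theory $(f,\Phi)$ is homotopic, through real bundle isomorphisms, to the differential of an immersion $g$.

Let $N_0\subset X_0$ be a sublevel set containing all critical points. It has a spine of dimension at most $n-1$. By general position, after a regular homotopy $g$ embeds $N_0$. Let $N_1\subset X_1$ be a sublevel set whose interior contains $g(N_0)$ and all critical points. The spines have codimension at least $3$ and $g$ is a homotopy equivalence, so $N_1\setminus\operatorname{int}g(N_0)$ is an $h$-cobordism.

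In dimension at least $6$, an $h$-cobordism with one end removed is a half-open collar of the other end, whatever its torsion \cite{sta}. Hence $g|_{N_0}$ extends to a diffeomorphism $X_0\to X_1$. Its differential is homotopic to $\Phi$, so it matches the almost complex structures up to homotopy. Now apply Theorem \ref{theorem:CE}.
\end{proof}

The next lemma is the argument of \cite{li}, Section 4.

\begin{lemma}\label{lemma:sub}
The total space of an algebraic vector bundle of positive rank over a smooth affine variety $U$ is a subcritical affine variety.
\end{lemma}
\begin{proof}
Embed the bundle in a trivial bundle $U\times\C^N$. Let $\psi$ be an exhausting strictly plurisubharmonic Morse function on $U$ with finitely many critical points. The restriction of $\psi+\|\cdot\|^2$ is exhausting and strictly plurisubharmonic. Its critical points are those of $\psi$ on the zero section, with the same indices, which are at most $\dim_\C U$.
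\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $X$ be as in the second assertion, with complex dimension $n$, and put $d=\min(n-1,4)$. Then $X$ is equivalent to a finite complex of dimension at most $d$. Apply Theorem \ref{theorem:AF} with $\kappa=[TX]-(n-d-1)$. The total space of $L\oplus\cO_U^{\,n-d-1}$ is affine and subcritical. It has the dimension, homotopy type and tangent class of $X$, so Proposition \ref{proposition:h} applies.

For the first assertion take $X=W\times\C$ if $\dim W\geq4$. In lower dimensions $W$ is a point or $\C$.
\end{proof}

\section{The case of projective manifolds}\label{section:proj}

Let $Y$ be a smooth projective variety of dimension $m\geq1$, with a very ample line bundle $\cO(1)$ of class $h\in K_0(Y)$. The Koszul complex of $m+1$ sections without a common zero shows that $(1-h)^{m+1}=0$.

Call a vector bundle $\mathcal E$ on $Y$ \textit{admissible} if some $\mathcal E$-torsor has affine total space. Admissible bundles exist by \cite{jou}. Adding any vector bundle to an admissible one preserves admissibility, since it replaces the torsor by a vector bundle over it. The rank can also be lowered.

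\begin{lemma}\label{lemma:cut}
Let $\mathcal E$ be admissible of rank greater than $m$. Suppose that $\mathcal E^\vee(j)$ is globally generated and $H^1(Y,\cO(j))=0$. Then there is an exact sequence
\[
0\to\mathcal E'\to\mathcal E\to\cO(j)\to0
\]
with $\mathcal E'$ admissible and $\mathcal E'^\vee(j)$ globally generated.
\end{lemma}
\begin{proof}
A general section of $\mathcal E^\vee(j)$ vanishes nowhere, which gives the sequence. The class of the affine torsor in $H^1(Y,\mathcal E)$ lifts to $H^1(Y,\mathcal E')$. The resulting $\mathcal E'$-torsor is a closed subvariety of the original one, hence affine. Finally, $\mathcal E'^\vee$ is a quotient of $\mathcal E^\vee$.
\end{proof}

\begin{lemma}\label{lemma:prouhet}
For any integer $a$, every element of $\Z[h^{\pm1}]$ is congruent modulo $(1-h)^m$ to a finite sum $\sum_{j\geq a}\epsilon_jh^j$ with $\epsilon_j\in\{-1,0,1\}$.
\end{lemma}
\begin{proof}
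For $c\geq1$, the product $h^i\prod_{k=0}^{m-1}(1-h^{2^kc})$ is divisible by $(1-h)^m$. Expanding it shows that $h^i$ is congruent to a signed sum of distinct monomials with exponents at least $i+c$. Write the given element as a sum of terms $\pm h^i$. Replace them one at a time, taking $c$ so large that the new exponents exceed $a$ and all those used before.
\end{proof}

\begin{proposition}\label{proposition:jouanolou}
Every $\kappa\in K_0(Y)$ of rank $m+1$ equals $[\mathcal E]+[L]$, where $\mathcal E$ is admissible of rank $m$ and $L$ is a line bundle.
\end{proposition}
\begin{proof}
Let $\mathcal E_0$ be admissible, and write $\kappa-[\mathcal E_0]=[\mathcal A]-[\mathcal A']$ with vector bundles $\mathcal A$ and $\mathcal A'$. Embed $\mathcal A'$ as a subbundle of some $\cO(k)^N$, with quotient $\mathcal A''$. Then $\mathcal E_0\oplus\mathcal A\oplus\mathcal A''$ is admissible of class $\kappa+Nh^k$. Choose $a>k$ so that its dual twisted by $\cO(a)$ is globally generated, and so that $H^1(Y,\cO(j))=0$ for all $j\geq a$.

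Apply Lemma \ref{lemma:prouhet} to $-N(h^k+\dots+h^{a-1})$ and multiply by $1-h$. We obtain
\begin{equation}\label{eq:moments}
(1-h)\sum_{j\geq a}\epsilon_jh^j=Nh^a-Nh^k\quad\text{in }K_0(Y).
\end{equation}
Put $\epsilon_{a-1}=N$, and choose $l\geq a$ with $\epsilon_j=0$ for $j\geq l$.

For $j=a,\dots,l$ in turn, we change the class of the bundle by $(\epsilon_j-\epsilon_{j-1})h^j$. If this coefficient is positive, we add copies of $\cO(j)$. If it is negative, we apply Lemma \ref{lemma:cut} repeatedly. Throughout step $j$, the dual twisted by $\cO(j)$ is globally generated. After step $j$ the rank is $m+1+\epsilon_j\geq m$, so the lemma is only ever applied to bundles of rank greater than $m$.

By (\ref{eq:moments}), the final bundle has class
\[
\kappa+Nh^k-Nh^a+(1-h)\sum_{j\geq a}\epsilon_jh^j=\kappa.
\]
It has rank $m+1$. One more application of Lemma \ref{lemma:cut}, with $j=l$, gives $\mathcal E$ and $L=\cO(l)$.
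\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:proj} and Corollary \ref{corollary:cotangent}]
Let $n=\dim_\C X$. Since $X$ is subcritical and $H^{2m}(X)\neq0$, we have $n\geq2m+1$. Lift $f^\ast[TX]-[TY]-(n-2m-1)$ to a class $\kappa\in K_0(Y)$, which has rank $m+1$. Take $\mathcal E$ and $L$ from Proposition \ref{proposition:jouanolou}, and let $U\to Y$ be an affine $\mathcal E$-torsor. The total space of the pullback of $L\oplus\cO^{\,n-2m-1}$ to $U$ is affine and subcritical by Lemma \ref{lemma:sub}. It has dimension $n$, is homotopy equivalent to $Y$, and has tangent class $f^\ast[TX]$. Proposition \ref{proposition:h} proves the theorem.

The tangent class of $T^\ast Y\times\C$ is $[TY]+[\Omega^1_Y]+1$, which is algebraic. This proves the corollary for projective manifolds. For $4$-manifolds it is a case of Theorem \ref{theorem:main}.
\end{proof}

\begin{remark}
Suppose that $Y$ contains no rational curves. The affine variety just constructed is a Zariski locally trivial bundle of affine spaces over $Y$, and every morphism from an affine space to $Y$ is constant. As in \cite{li}, Section 5, it therefore determines $Y$ among projective manifolds without rational curves. So the abundance found in \cite{li} persists in every dimension. If a closed manifold $Q$ underlies uncountably many non-isomorphic projective varieties without rational curves, then uncountably many non-isomorphic affine varieties are Stein deformation equivalent to $T^\ast Q\times\C$.
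\end{remark}

\begin{thebibliography}{99}
\bibitem{af} A. Andreotti and T. Frankel, \textit{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).
\bibitem{adf} A. Asok, B. Doran and J. Fasel, \textit{Smooth models of motivic spheres and the clutching construction}, arXiv:1408.0413.
\bibitem{ado} A. Asok, A. Dubouloz and P. A. \O stv\ae r, \textit{Geometric models for algebraic suspensions}, arXiv:2112.08241.
\bibitem{blr} S. Bosch, W. L\"utkebohmert and M. Raynaud, \textit{N\'eron models}, Springer, 1990, Chapter 3.
\bibitem{cm} R. Casals and E. Murphy, \textit{Legendrian fronts for affine varieties}, Duke Math. J. 168 (2019).
\bibitem{ce} K. Cieliebak and Y. Eliashberg, \textit{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.
\bibitem{ful} W. Fulton, \textit{Intersection theory}, second edition, Springer, 1998.
\bibitem{jou} J.-P. Jouanolou, \textit{Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341 (1973).
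\bibitem{kz} S. Kaliman and M. Zaidenberg, \textit{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999).
\bibitem{li} Y. Li, \textit{Abundance of affine algebraic structures on stabilized cotangent bundles of surfaces}, arXiv:2608.30440.
\bibitem{maz} B. Mazur, \textit{Stable equivalence of differentiable manifolds}, Bull. Amer. Math. Soc. 67 (1961).
\bibitem{mcl} M. McLean, \textit{The growth rate of symplectic homology and affine varieties}, Geom. Funct. Anal. 22 (2012).
\bibitem{mor} J. Morgan, \textit{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978).
\bibitem{sta} J. Stallings, \textit{On infinite processes leading to differentiability in the complement of a point}, in Differential and Combinatorial Topology, Princeton, 1965.
\bibitem{tot} B. Totaro, \textit{Complexifications of nonnegatively curved manifolds}, J. Eur. Math. Soc. 5 (2003).
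\bibitem{ver} J.-L. Verdier, \textit{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).
\bibitem{whi} J. H. C. Whitehead, \textit{A certain exact sequence}, Ann. of Math. 52 (1950).
\end{thebibliography}

\end{document}
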